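\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\nn}{\mathbb N}
\newcommand{\XX}{\overline{\mathbb X}}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\til}{\widetilde}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dvol}{d\mathrm{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Inverse Scattering at Fixed Energy on ACH Manifolds}
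\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an asymptotically complex hyperbolic manifold of real dimension $2n+2$ is determined
up to isometry by its scattering operator at a single energy, restricted to any nonempty open subset
of the boundary. This holds at every energy above the bottom of the continuous spectrum. It also holds
at all other admissible real or complex energies, except for at most $n+1$ explicit negative values,
where we give counterexamples.
\end{abstract}
\maketitle

\section{Introduction}

Much is known about inverse scattering on \emph{real} asymptotically hyperbolic manifolds.
Joshi and S\'a Barreto \cite{JS} showed that the scattering operator at one energy, outside a discrete
set, determines the Taylor series of the metric at infinity. The scattering operator at all energies
determines the manifold, by S\'a Barreto \cite{SB} for data on the whole boundary and by Hora and
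S\'a Barreto \cite{HS} for data on an open subset. Isozaki and Lassas \cite{IL} treat more general
ends at all energies, when the metric on one end is known. Asymptotically complex hyperbolic (ACH)
manifolds were introduced by Epstein, Melrose and Mendoza \cite{EMM}. Their scattering operator was
studied in \cite{GS,HPT}, and their inverse problem by Guillarmou and S\'a Barreto \cite{GS}.

We recall the setting. Let $\bar X$ be a compact connected manifold with boundary, of dimension $2m$,
where $m=n+1\geq2$, and let $X$ be its interior. The boundary carries a contact form $\Theta$, with
Reeb field $T$, and a complex structure $J$ on $\ker\Theta$ such that $d\Theta(\cdot,J\cdot)$ is
symmetric and positive. In a collar $[0,\eps)_\rho\times\pl X$, let $\mc V$ be the
$C^\infty$ module spanned by $\rho\pl_\rho$, $\rho^2T$ and the fields $\rho Z$ with $Z\in\ker\Theta$.
A metric $g$ on $X$ is ACH if, in some collar,
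\begin{equation}\label{ach}
g=\frac{4d\rho^2+d\Theta(\cdot,J\cdot)}{\rho^2}+\frac{\Theta^2}{\rho^4}+\rho g',
\end{equation}
where $g'(Y,Y')$ is smooth up to $\rho=0$ for all $Y,Y'\in\mc V$; see \cite[Section 3]{GS}.
The Laplacian $\Delta_g\geq0$ has continuous spectrum $[m^2/4,\infty)$ and a finite set
$\sigma_{\rm pp}\subset(0,m^2/4)$ of eigenvalues. We write $E=\la(m-\la)$ for the energy and call
$\la$ \emph{admissible} if
\[
\Re\la\geq m/2,\qquad 4\la\notin\zz,\qquad E\notin\sigma_{\rm pp}.
\]
This leaves out of the half plane only the threshold and the possible poles of the scattering
operator. For admissible $\la$ and $f\in C^\infty(\pl X)$ there is a unique solution of
\begin{equation}\label{poisson}
(\Delta_g-E)u=0,\qquad u=\rho^{2(m-\la)}F_-+\rho^{2\la}F_+,\qquad F_\pm\in C^\infty(\bar X),\quad
F_-|_{\pl X}=f,
\end{equation}
and the scattering operator is $S(\la)f=F_+|_{\pl X}$.

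Theorem 1.4 of \cite{GS} states that two ACH manifolds with the same boundary and the same contact
structure are isometric if their scattering operators agree on the whole boundary for all $\la$ with
$\Re\la=m/2$, $\Im\la\neq0$. We show that one $\la$ and one open set are enough. Let
\[
\mc E_n=\Big\{-\frac n8\,k(2n+2-k):\ k=1,\dots,n+1\Big\}.
\]

\begin{theo}\label{main}
Let $(X_1,g_1)$ and $(X_2,g_2)$ be ACH manifolds of dimension $2n+2$ whose boundaries have a
nonempty open set $\Gamma$ in common. Let $\la$ be admissible for both, with
$\la(n+1-\la)\notin\mc E_n$. If
\begin{equation}\label{data}
S_1(\la)f|_\Gamma=S_2(\la)f|_\Gamma\quad\text{for all } f\in C_0^\infty(\Gamma),
\end{equation}
then there is a diffeomorphism $\Phi:\bar X_1\to\bar X_2$ with $\Phi=\Id$ on $\Gamma$ and
$\Phi^*g_2=g_1$.
\end{theo}

Every $\la$ with $\Re\la=m/2$ and $\Im\la\neq0$ is allowed. The contact structures on $\Gamma$ are
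not assumed to agree, and the rest of the two boundaries is unrelated. The condition on the energy
cannot be removed.

\begin{theo}\label{sharp}
If $\Re\la\geq m/2$, $4\la\notin\zz$ and $\la(n+1-\la)\in\mc E_n$, then there are two non-isometric
ACH metrics on $\rr\times S^{2n+1}$ with the same $S(\la)$ on the whole boundary.
\end{theo}

For $n=1$ the exceptional energies are $-3/8$ and $-1/2$, and Theorem \ref{sharp} applies to both.
At an exceptional energy the proof of Theorem \ref{main} still shows that the two metrics are
conformal. The conformal factor solves an equation of Yamabe type, as in the counterexamples of
Daud\'e, Kamran and Nicoleau \cite{DKN} for disjoint data on compact manifolds.

The boundary control method of \cite{GS} needs all energies. We use instead the method by which
OpenAI \cite{OA} recently solved the smooth anisotropic Calder\'on problem on compact manifolds. One
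continues a mixed Green kernel towards the diagonal, and improves a bound on the difference of the
metrics along the way. C\^arstea, Feizmohammadi, Krupchyk and Uhlmann \cite{CFKU} extended that
result to complex potentials and simplified the proof. Their main estimate comes from the convexity
of the distance function of a negatively curved conformal metric. Lemma \ref{extend} below is a
uniform special case of the continuation criterion of \cite{OA}. Lemma \ref{energy} is a version of
the estimate of \cite{CFKU}, and Lemma \ref{improve} follows the moment and interpolation arguments of
both papers.

These results start from an open set on which the metrics are known to agree, obtained by attaching
a cap to the boundary. No cap can be attached to an ACH manifold. Its boundary is at infinite
distance, and no conformal multiple of $g$ extends to a metric on $\bar X$. The new parts of the proof
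address this. We determine the Taylor series of the metric from a model problem on the Heisenberg
group. We construct the mixed kernel from data at infinity, at all parabolic scales. We then continue
it uniformly over a region of infinite volume. Finally, the Weyl tensor of complex hyperbolic space
controls the conformal factor globally. Since uniformity is needed throughout, we give complete
proofs and do not rely on the theorems of \cite{OA,CFKU}.

The paper is organized as follows. Section \ref{model} describes the model case and the facts we use
from \cite{EMM,GS}. The Taylor series at the boundary is recovered in Section \ref{taylor}.
Section \ref{carleman} contains the Carleman estimates, and Section \ref{mixed} the construction of the
mixed kernel. A local uniqueness theorem is proved in Section \ref{local}, and Theorems \ref{main}
and \ref{sharp} in Section \ref{inverse}. An appendix computes some integrals of Whittaker functions.

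\section{The model case and the resolvent}\label{model}

\subsection{The model spaces}
Let $H=\rr_t\times\cc^n_\omega$ be the Heisenberg group with its standard contact form $\Theta$, and
let $\XX=[0,\infty)_\rho\times H$. We write $x=(\rho,z)$ and $y=(\rho',z')$ for points of $\XX$.
Let $T=\pl_t$, and let $Z_1,\dots,Z_{2n}$ be the standard left invariant frame of $\ker\Theta$,
with $[Z_i,Z_{i+n}]=T$. The complex hyperbolic metric and its Laplacian are
\[
g_0=\frac{4d\rho^2+2|d\omega|^2}{\rho^2}+\frac{\Theta^2}{\rho^4},\qquad
\Delta_{g_0}=-\frac14(\rho\pl_\rho)^2+\frac m2\rho\pl_\rho-\rho^2\sum Z_i^2-\rho^4T^2 .
\]
The volume form is a multiple of $\rho^{-2m-1}d\rho\,dz$, the module $\mc V$ has the frame
$\rho\pl_\rho,\rho Z_i,\rho^2T$, and the dilations are
$\delta_\ell(\rho,t,\omega)=(\ell\rho,\ell^2t,\ell\omega)$.

To pass through interior points we will also use the \emph{real model}. There $H=\rr^{2n+1}$,
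$g_0=4\rho^{-2}(d\rho^2+|dz|^2)$, the frame of $\mc V$ is $\rho\pl_\rho,\rho\pl_{z_i}$, and
$\delta_\ell x=\ell x$.

In both models let $\delta_{z,\ell}$ be $\delta_\ell$ followed by left translation by $z$. This is
an isometry. Let $\|x\|$ be homogeneous of degree one under $\delta_\ell$ and equal to $1$ on the
Euclidean unit sphere $|x|=1$. The sectional curvatures of $g_0$ are at most $-1/4$. With
$b=-2\log\rho$ we have
\begin{equation}\label{geom}
|db|=1,\qquad \Hess b\geq\tfrac12(g_0-db^2),\qquad
e^{d_{g_0}(x,y)/2}\asymp\frac{(\rho+\rho'+\|z^{-1}z'\|)^2}{\rho\rho'} .
\end{equation}
A tensor, or the set of coefficients of an operator, is $O(\rho^\infty)$ if all its covariant
derivatives are $O(\rho^j)$ for every $j$.

\subsection{Gauge transformations and ends}
We consider triples $(g,P,G)$, where $P=\Delta_g+V$ with $V$ smooth and complex valued, and $G$ is a
symmetric kernel with $P_xG(x,y)=\delta_y$. A diffeomorphism $F$ and a function $c>0$ act on such
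triples by
\begin{equation}\label{gauge}
(F,c)^*(g,P,G)=\Big(c^{2/n}F^*g,\ \ c^{-1-2/n}(F^*P)\,c,\ \ \frac{G(F(x),F(y))}{c(x)c(y)}\Big).
\end{equation}
Solutions transform by $u\mapsto c^{-1}F^*u$.

\begin{defn}\label{end}
Let $\Re a>0$. A triple defined near the origin of $\XX$, for $\rho>0$, is an \emph{end of exponent
$a$} if the following hold.
\begin{itemize}
\item[(i)] $V$ and the coefficients of $g$ in the frame of $\mc V$ are smooth up to $\rho=0$, and the
latter equal those of $g_0$ at the origin.
\item[(ii)] The functions $(\rho\rho')^{-a}G(\delta_{z,\ell}x,\delta_{z,\ell}y)$ are bounded in
$C^\infty$ on each compact subset of $\XX\times\XX$ disjoint from the diagonal, uniformly for small
$(z,\ell)$.
\end{itemize}
We set $G^0=(\rho\rho')^{-a}G$. Two ends with the same model and exponent are \emph{tangent} if
$g_1-g_2$ and $V_1-V_2$ are $O(\rho^\infty)$, and $G_1^0-G_2^0$ vanishes to infinite order on
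$\{\rho=\rho'=0,\ z\neq z'\}$.
\end{defn}

To \emph{rescale} means to pull back by $\delta_{z,\ell}$ with $(z,\ell)$ small. By (i), the rescaled
metrics tend to $g_0$ as $(z,\ell)\to0$, uniformly with all covariant derivatives on bounded subsets
of $\XX$. So $g$ has bounded geometry near the origin. By (ii), $G$ is bounded with its derivatives at any
fixed distance from the diagonal. Subtracting a Hadamard parametrix and using elliptic estimates on small
balls, we get, uniformly for $d_g\leq1/2$,
\begin{equation}\label{hadamard}
\big|\nabla^j\big(G-c_nd_g^{-2n}\big)\big|\leq C_j\,d_g^{\,2-2n-j}\,|\log d_g| .
\end{equation}

\subsection{The resolvent}
Let $(X,g)$ be ACH and $\la$ admissible. Let $P=\Delta_g-E$, and let $G$ be the kernel of the
resolvent $R(\la)$. By a \emph{chart} at a boundary point we mean the collar together with Darboux
coordinates centered at that point, in which $J$ is standard at the origin. We use the following
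results of \cite{EMM}, in the form given in \cite[Theorem 5.1, Propositions 5.2 and 6.2, and the proof
of Theorem 6.3]{GS}.
\begin{itemize}
\item[(R1)] $R(\la)$ maps the space $\dot C^\infty(\bar X)$ of functions vanishing to infinite order at
$\pl X$ continuously to $\rho^{2\la}C^\infty(\bar X)$. The kernel $G^0=(\rho\rho')^{-2\la}G$ is smooth on
$\bar X\times\bar X$ off the diagonal.
\item[(R2)] In a chart, $(g,P,G)$ is an end of exponent $2\la$. For $z=0$ and $\ell\to0$, the functions
in (ii) converge to the corresponding function for $g_0$.
\item[(R3)] Let $\mc P(x,z')=2(2\la-m)\rho^{2\la}G^0(x;0,z')$. The solution $\mc Pf$ of \eqref{poisson}
is the integral of $\mc P(x,z')f(z')$ against the density $|\Theta\wedge d\Theta^n|$. Off the diagonal,
$S(\la)$ has the kernel $S(z,z')=2(2\la-m)G^0(0,z;0,z')$.
\end{itemize}
Here (R2) expresses that $G$ lifts to the parabolic blow-up of the boundary diagonal, with the
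resolvent of $g_0$ as normal operator. For $g_0$ the Poisson kernel is left invariant, and
\begin{equation}\label{modelpoisson}
\mc P_0(x,0)=C_\la\,\rho^{2\la}\big(t^2+(\rho^2+|\omega|^2/2)^2\big)^{-\la},\qquad C_\la\neq0 .
\end{equation}

If $Y\in\rho\mc V$ and $c\in1+\rho C^\infty(\bar X)$, we call $(\exp Y,c)$ a \emph{boundary gauge
transformation}. Its rescalings tend smoothly to the identity. It therefore preserves \eqref{ach}
and (R1)--(R3), with $-E$ replaced by a potential $V\in-E+\rho C^\infty(\bar X)$. It does not change
$S(\la)$.

\section{The Taylor series at the boundary}\label{taylor}

\begin{prop}\label{jets}
Let $\la$ be admissible for both manifolds, assume \eqref{data}, and let $z_0\in\Gamma$. After
multiplying $\rho_2$ by a constant and applying a boundary gauge transformation on $\bar X_2$, the
triples $(g_j,P_j,G_j)$ are tangent ends in a common chart at $z_0$.
\end{prop}

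We first identify the pseudohermitian structures. In Darboux coordinates for $\Theta_j$ centered at
$z\in\Gamma$, (R2) and \eqref{modelpoisson} give
\begin{equation}\label{leading}
S_j(z,z')=C_\la\big(t^2+|\omega|_{J_j}^4/4\big)^{-\la}(1+o(1))\qquad\text{as } z'=(t,\omega)\to0,
\end{equation}
where $|\omega|_J^2=\frac12d\Theta(\omega,J\omega)$. Along a curve $z'(s)$ issued from $z$ with
velocity $v$, the expression in parentheses is $\Theta_j(v)^2s^2+O(s^3)$, and it is $O(s^4)$ if
$\Theta_j(v)=0$. Hence \eqref{data} implies $\Theta_2=\alpha\Theta_1$ on $\Gamma$. Taking the densities
into account, it also gives $|\alpha|^{m-2\la}=1$, so $\alpha$ is constant near $z_0$.

Changing the signs of $\Theta_2$ and $J_2$, we may assume $\alpha>0$. Replacing $(\rho_2,\Theta_2)$ by
$(\alpha^{-1/2}\rho_2,\alpha^{-1}\Theta_2)$ multiplies $S_2(\la)$ by $\alpha^{2\la-m}=1$. So we may
assume $\Theta_1=\Theta_2$ near $z_0$, and then \eqref{leading} gives $J_1=J_2$. We identify the
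collars over a neighborhood $\Gamma_0\Subset\Gamma$ of $z_0$. There $g_2-g_1=O(\rho)$ in the frame of
$\mc V$.

The higher order terms are governed by the following model problem. For $k\geq1$ consider
\begin{equation}\label{pdot}
\dot P=\rho^k\Big(v-h^{00}\rho^4T^2-2\rho^3\sum h^{0i}Z_iT-\rho^2\sum h^{il}Z_iZ_l\Big),
\qquad h^{00}+\sum h^{ii}=0,
\end{equation}
where $v\in\cc$ and $h$ is a constant real symmetric matrix.

\begin{lem}\label{linear}
Suppose that, whenever $f,f'\in C_0^\infty(H)$ have disjoint supports,
\begin{equation}\label{form}
\mc B(f,f'):=\int\big(\dot P\,\mc P_0T^kf\big)\big(\mc P_0T^kf'\big)\,\dvol_{g_0}=0 .
\end{equation}
Then $v=0$ and $h=0$.
\end{lem}

We first deduce the proposition from the lemma.

\begin{proof}[Proof of Proposition \ref{jets}]
Suppose that $g_2-g_1$ and $V_2-V_1$ are $O(\rho^k)$ over $\Gamma_0$, with $k\geq1$. Add to the
gauge field $Y$ the term $\rho^{k+1}(f_1\pl_\rho+Z)+\rho^{k+2}f_2T$, and add $\rho^kf_3$ to $c^{2/n}$.
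Here the functions $f_i$ and the section $Z$ of $\ker\Theta$ depend only on $z$. This changes $g_2$ and
$V_2$ only at orders $k$ and higher. In an orthonormal frame containing $\frac12\rho\pl_\rho$, the
coefficient of $\rho^k$ in $g_2$ changes as follows. The mixed normal and tangential entries change by
nonzero multiples of the components of $Z$ and of $f_2$. The normal entry changes by $2kf_1+f_3$. The
tangential trace changes by $-4mf_1+(2n+1)f_3$. This system is invertible, so we can make the
coefficient of $\rho^k$ in $g_2-g_1$ tangential and trace free.

Take a chart at any point of $\Gamma_0$ and rescale by $\delta_\ell$. Then $\ell^{-k}(P_2-P_1)$ has
coefficients $O(\rho^k)$. As $\ell\to0$ it tends to an operator \eqref{pdot}, in which $h$ and $v$ are
the coefficients of $\rho^k$ in $g_2^{-1}-g_1^{-1}$ and $V_2-V_1$ at that point. We verify
\eqref{form}.

By (ii) and (R3), the rescaled Poisson kernels satisfy, uniformly in $\ell$,
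\[
|\nabla_x^i\,T_{z'}^l\,\mc P_j(x,z')|\leq C\rho^{2\Re\la}\big(\rho+\|z^{-1}z'\|\big)^{-4\Re\la-2l}.
\]
In the rescaled picture let $u_j=\mc P_jT^kf$ and $u'=\mc P_1T^kf'$. By (R2) they converge to the model
solutions, smoothly in $\rho>0$. Together with their covariant derivatives, the $u_j$ are
\begin{equation}\label{ubounds}
O\big(\rho^{2(m-\Re\la)}(1+|\log\rho|)\big)\ \text{ near }\supp f,\qquad
O\big(\rho^{2\Re\la}(1+\|x\|)^{-4\Re\la-2k}\big)\ \text{ elsewhere}.
\end{equation}
The same holds for $u'$ and $\supp f'$. As the supports are disjoint, products of derivatives of
$u_j$ and $u'$ are $O(\rho^{2m}(1+|\log\rho|)(1+\|x\|)^{-2m-4k})$.

Let $\chi$ be the rescaling of a fixed cutoff supported in the chart and equal to $1$ near the origin.
By \eqref{data}, both leading coefficients of $\chi(u_1-u_2)$ vanish. Its product with $u'$ is
therefore $O(\rho^{2m+1})$, and Green's formula has no boundary term. This gives
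\[
\int\chi\,\big((P_2-P_1)u_2\big)\,u'\,\dvol_{g_1}=-\int\big([P_1,\chi](u_1-u_2)\big)\,u'\,\dvol_{g_1}.
\]
The commutator has coefficients $O(\ell\rho)$ and is supported where $\|x\|\asymp1/\ell$. So the right
side is $O(\ell^{4k})$. Dividing by $\ell^k$ and using dominated convergence, we get \eqref{form}.

By Lemma \ref{linear}, $g_2-g_1$ and $V_2-V_1$ are $O(\rho^{k+1})$ over $\Gamma_0$. By induction and
Borel's lemma for $Y$ and $c$, we can make them $O(\rho^\infty)$. Finally,
\[
P_j(\rho^{2\la+k}f(z))=-\tfrac k4(k+4\la-2m)\rho^{2\la+k}f+O(\rho^{2\Re\la+k+1}),
\]
and the coefficient is nonzero for $k\geq1$. The equations in $x$ and $y$ thus determine the Taylor
series of $G_j^0$ at $\rho=\rho'=0$ from its value there. These values agree by \eqref{data} and (R3).
\end{proof}

\begin{proof}[Proof of Lemma \ref{linear}]
Put $\mu=\la-m/2$ and $p=k/2$. We first extend $\mc B$ to all Schwartz functions $f,f'$. The function
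$\mc P_0T^kf$ has the form \eqref{poisson}. Its Taylor coefficients and remainders decay in $z$ as in
\eqref{ubounds}, and depend continuously on $f$; this follows from a partition of unity and left
invariance. Integrating first in $z$, we can thus write $\mc B(f,f')=\int_0^\infty I(\rho)\,d\rho/\rho$.
Here $I$ is $O(\rho^{-k})$ at infinity, and has an expansion at $0$ in the powers $\rho^{k+j}$ and
$\rho^{k+j\pm4\mu}$, $j\geq0$. None of these exponents is zero, and we define $\mc B$ as the finite
part of the integral.

This bilinear form is continuous, left invariant, and homogeneous under dilations of a degree congruent
to $4\la$ modulo $\zz$. By \eqref{form} its convolution kernel is supported at the origin. A nonzero
homogeneous distribution supported at the origin has integer degree. Hence $\mc B=0$.

On functions $e^{it}\varphi(\omega)$, the operator $-\sum Z_i^2$ is the Landau Hamiltonian. Its
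eigenvalues are $2\nu$, where $\nu=j+n/2$ and $j\geq0$. Let $\Pi_j$ be the spectral projections. Take
\[
T^kf=\int\alpha(\tau)e^{i\tau t}\varphi(\sqrt\tau\,\omega)\,d\tau,\qquad
\alpha\in C_0^\infty(0,\infty),
\]
with $\varphi=\Pi_j\varphi$ a Schwartz function. The kernel \eqref{modelpoisson} is $U(n)$ invariant,
so $\mc P_0$ commutes with $T$ and $\sum Z_i^2$. Separating variables, we find that $\mc P_0$
multiplies the integrand by $C_j\tau^\mu\rho^mf_\nu(2\tau\rho^2)$, with $C_j\neq0$. Here $f_\nu$ is the
solution, decaying at infinity, of
\begin{equation}\label{whittaker}
(w\pl_w)^2f_\nu=(\mu^2+\nu w+w^2/4)f_\nu ,
\end{equation}
normalized as in the Appendix. Let $f'$ be the complex conjugate of a function of the same type, with
$j',\nu'$ in place of $j,\nu$. By Plancherel's formula in $t$, the identity $\mc B(f,f')=0$ becomes
\begin{equation}\label{matrix}
\Pi_{j'}\Big(vM_p+\frac{h^{00}}4M_{p+2}-\frac{i}{\sqrt2}M_{p+3/2}\sum h^{0l}Z_l
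-\frac12M_{p+1}\sum h^{il}Z_iZ_l\Big)\Pi_j=0 .
\end{equation}
Here $M_s=M_s(\nu,\nu')$ is the finite part of $\int_0^\infty w^sf_\nu f_{\nu'}\,dw/w$. By
Lemma \ref{moments}, the four moments are nonzero when $j$ is large and $|j-j'|\leq2$.

Each $Z_l$ is the sum of a creation and an annihilation operator. Taking $j'=j+1$ in \eqref{matrix}
gives $h^{0l}=0$. Taking $j'=j+2$ shows that the $J$ anti-invariant part of $(h^{il})$ vanishes. So
$(h^{il})$ is a Hermitian form. On the range of $\Pi_j$ it acts, up to a nonzero factor and a scalar
term, as it does on polynomials of degree $j$ in $\cc^n$ by derivation. For $j'=j$, \eqref{matrix} says
that this action is scalar. Hence $h^{il}=\gamma\delta_{il}$ and $h^{00}=-2n\gamma$, and
\[
vM_p+\gamma\nu M_{p+1}-\frac{n\gamma}2M_{p+2}=0 .
\]
Put $v'=v/(p(p^2-4\mu^2))$. Eliminating $M_p$ by Lemma \ref{moments}(a), we get
\[
\big(\gamma+(4p+2)v'\big)\nu M_{p+1}+\big((p+1)v'-n\gamma/2\big)M_{p+2}=0 .
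\]
By Lemma \ref{moments}(b), $M_{p+2}/(\nu M_{p+1})$ is nonzero for large $\nu$ and tends to $0$. So both
coefficients vanish, which gives $(p+1+n(2p+1))v'=0$. Thus $v=\gamma=0$.
\end{proof}

\section{Carleman estimates}\label{carleman}

We use interior unique continuation and the three ball inequality for second order elliptic operators
with smooth coefficients and real principal part. We also use the following form of H\"ormander's
estimate. Let $g$ have bounded geometry, and let $P$ be $\Delta_g$ plus terms of lower order with
bounded coefficients. Let $\Psi$ be a real function with $\Lambda=|d\Psi|$, such that
\[
|\nabla^j\Psi|\leq C_0\Lambda\quad(1\leq j\leq4),\qquad
\tr_\Pi\Hess\Psi\geq\Lambda/C_0\quad\text{for every $2$-plane }\Pi .
\]
If $\inf\Lambda$ is large enough in terms of $C_0$ and the bounds, then
\begin{equation}\label{carl}
\|e^\Psi u\|_{L^2}\leq C\|e^\Psi Pu\|_{L^2},\qquad u\in C_0^\infty .
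\end{equation}
Indeed, $\Lambda$ is comparable to a constant on balls of a fixed small radius. On such a ball
\cite[Theorem 8.3.1]{H} bounds $\Lambda^{3/2}e^\Psi u$ and $\Lambda^{1/2}e^\Psi\nabla u$. These terms
absorb the commutators with a uniform partition of unity.

Now consider an end. For a large constant $A$ let
\[
\phi=1-A\rho^{1/2}-|z|^2,\qquad \mc C=\{\phi>-4\}\subset\XX .
\]
On $\mc C$ we have $A\rho^{1/2}\leq5$, and the covariant derivatives of $|z|^2$ are
$O(\rho)=O(\rho^{1/2}/A)$. For $g_0$ we have
$\Hess(-\rho^{1/2})=\frac14\rho^{1/2}(\Hess b-\frac14db^2)$, whose trace on any $2$-plane is at least
$\rho^{1/2}/16$ by \eqref{geom}. We can therefore fix $A$ so that, for all rescalings of $g$, we have on
$\mc C$
\begin{equation}\label{phi}
\begin{gathered}
|\nabla^j\phi|\leq C_jA\rho^{1/2}\ \ (j\geq1),\qquad \langle d\phi,db\rangle\geq A\rho^{1/2}/5,\\
\tr_\Pi\Hess\phi\geq A\rho^{1/2}/20,\qquad \tr_\Pi\Hess b\geq1/3,
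\end{gathered}
\end{equation}
and the sectional curvatures are at most $-1/5$.

Let $P^a=\rho^{-a}P\rho^a$ and $\gamma U=(\pl_\rho^jU|_{\rho=0})_{0\leq j\leq N}$. In this section
$C^k$ and $H^k$, and $L^2$ unless a volume form is indicated, refer to the coordinates $(\rho,z)$.

\begin{lem}\label{twoconst}
There is $N$ such that the following holds uniformly for all rescalings. Let
$U\in C^{N+2}(\overline{\mc C})$ be smooth in $\rho>0$, with
\[
\|\gamma U\|_{C^2}+\sup\rho^{-N-1}|P^aU|\leq\eps\leq M,\qquad \|U\|_{C^{N+2}}\leq M .
\]
Then $\|U\|_{L^2(\{\phi>1-\kappa\})}\leq C\eps^{1-\kappa}M^\kappa$ for $0<\kappa<1$.
\end{lem}

\begin{proof}
By \eqref{phi}, the weight $\Psi=\frac12(N-m)b+\tau\phi$ satisfies the hypotheses of \eqref{carl} for
all $\tau\geq0$, with $C_0$ independent of $N$ and $\tau$. We fix $N$ so large that \eqref{carl} holds
for $P^a$.

Let $U_N$ be the Taylor polynomial of $U$ in $\rho$ of degree $N$, and let $U'=U-U_N$. Then
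$|U'|+|dU'|_g\leq CM\rho^{N+1}$. The operator $P^a$ preserves orders of vanishing, so
$P^aU_N=P^aU-P^aU'=o(\rho^N)$. Taylor's formula then gives
$|P^aU_N|\leq C\|\gamma U\|_{C^2}\rho^{N+1}$. Hence $|P^aU'|\leq C\eps\rho^{N+1}$.

Let $\chi$ be a function of $\phi$ equal to $1$ for $\phi\geq0$ and to $0$ for $\phi\leq-1$. We have
$e^\Psi=\rho^{m-N}e^{\tau\phi}$, and $\rho^{m+1}$ is in $L^2(\mc C,\dvol_g)$. So \eqref{carl} extends to
$\chi U'$ by cutting off near $\rho=0$. Since $\phi\leq1$, it gives
\[
e^{(1-\kappa)\tau}\|U'\|_{L^2(\{\phi>1-\kappa\})}\leq C(e^\tau\eps+M).
\]
We take $e^\tau=M/\eps$ and add the bound for $U_N$.
\end{proof}

\begin{cor}\label{ucp}
The following hold uniformly for all rescalings.
\begin{itemize}
\item[(a)] If $P^aU=0$ on a connected open set, $U$ is $C^{N+2}$ up to $\rho=0$ near a boundary point,
and $\gamma U=0$ there, then $U=0$.
\item[(b)] Let $\Omega\subset\XX$ be a Euclidean half ball or half shell centered at the origin, let
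$\mc N\Subset\Omega$ be relatively open with Lipschitz boundary, and let $l\in\nn$. There is $\theta>0$
such that, for all large $k$,
\[
\|U\|_{H^l(\mc N)}\leq C_k\|\gamma U\|_{L^2}^\theta\|U\|_{H^k(\Omega)}^{1-\theta}
\qquad\text{if } P^aU=0\text{ in }\Omega .
\]
If $\Omega$ is a half ball, any prescribed $\theta<1$ is allowed when $\mc N$ is a small enough
neighborhood of the origin and $k$ is large enough.
\end{itemize}
\end{cor}

\begin{proof}
For (a), apply the lemma to a small rescaled copy of $\mc C$ and use interior unique continuation.
For (b), let $\mc N'$ be a slightly larger set. Cover its boundary part by copies of $\{\phi>1/2\}$
for which the corresponding copies of $\mc C$ lie in $\Omega$. Reach the rest of $\mc N'$ by three ball
inequalities. This bounds the $L^2(\mc N')$ norm with a fixed positive exponent. Interpolation with
$H^k$ replaces $\|\gamma U\|_{C^2}$ by $\|\gamma U\|_{L^2}$, and $L^2(\mc N')$ by $H^l(\mc N)$. It
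multiplies the exponent by a factor that tends to $1$ as $k\to\infty$. For the last assertion take
$\kappa$ small in the lemma.
\end{proof}

Part (a) uses only property (i) of an end. It goes back to Mazzeo \cite{M} in the real case; for
recent complex versions see \cite{EG,LL}.

\section{The mixed kernel}\label{mixed}

A \emph{joint solution} is a function $K(x,y)$ with $P_{1,x}K=P_{2,y}K=0$. Joint solutions have the
unique continuation property, because $P_{1,x}+P_{2,y}$ is elliptic. The goal of this section is the
following result, in which $g=g_1$.

\begin{prop}\label{kernel}
Consider two tangent ends, and let $0<r_0<1$. There is a joint solution $K$, defined for $y$ near the
origin and $r_0<d_g(x,y)<1$, such that $K-G_1=O(\rho^\infty)$.
\end{prop}

The proof rests on two lemmas. The first is the common basis method for separately harmonic functions,
compare \cite{Z}. Tensor products are Hilbert tensor products.

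\begin{lem}\label{cross}
For $j=1,2$, let $\gamma_j:H_j\to B_j$ and $L_j:H_j\to Y_j$ be bounded maps of Hilbert spaces, with
$\gamma_j$ injective and
\[
\|L_ju\|\leq C\|\gamma_ju\|^{\theta_j}\|u\|^{1-\theta_j},\qquad
0<\theta_j<1,\qquad \theta_1+\theta_2>1 .
\]
Suppose that $k_1\in H_1\otimes B_2$ and $k_2\in B_1\otimes H_2$ have the same image in
$B_1\otimes B_2$. Then there are $K_i\in H_1\otimes H_2$ such that $(1\otimes\gamma_2)K_i\to k_1$,
$(\gamma_1\otimes1)K_i\to k_2$, and $(L_1\otimes L_2)K_i$ converges. The limit has norm at most
$C'(\|k_1\|+\|k_2\|)$, where $C'$ depends only on $C$, the $\theta_j$, and a bound for $\|\gamma_j\|$.
\end{lem}

\begin{proof}
We may assume $\|\gamma_j\|\leq1$. Let $H_j^p$, $p\geq0$, be the spectral subspace of
$\gamma_j^*\gamma_j$ for the interval $(4^{-p-1},4^{-p}]$. On it $\|\gamma_ju\|\asymp2^{-p}\|u\|$. The
spaces $\gamma_jH_j^p$ are closed and mutually orthogonal. By injectivity, $k_1$ lies in
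$H_1\otimes\overline{\gamma_2H_2}$ and $k_2$ lies in $\overline{\gamma_1H_1}\otimes H_2$.

Let $K^{pq}\in H_1^p\otimes H_2^q$ be the element that $\gamma_1\otimes\gamma_2$ sends to the
projection of the common image on $\gamma_1H_1^p\otimes\gamma_2H_2^q$. Then
$(1\otimes\gamma_2)K^{pq}$ and $(\gamma_1\otimes1)K^{pq}$ are the corresponding orthogonal components
of $k_1$ and $k_2$. Hence $\|K^{pq}\|\leq2^{1+\min(p,q)}(\|k_1\|+\|k_2\|)$, and
\[
\|(L_1\otimes L_2)K^{pq}\|\leq C\,2^{\min(p,q)-\theta_1p-\theta_2q}(\|k_1\|+\|k_2\|).
\]
This is summable. We take $K_i=\sum_{p,q\leq i}K^{pq}$.
\end{proof}

\begin{lem}\label{extend}
For $j=1,2$, let $P_j$ be $\Delta_{g_j}$ plus smooth terms of lower order, on a ball centered at $0$.
Let $\varrho(x,y)$ be a smooth real function. Suppose that at $(0,0)$ we have $\varrho=0$,
$\frac12\leq|d_x\varrho|,|d_y\varrho|\leq2$, and, for some $\kappa>0$,
\begin{equation}\label{levi}
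\Hess\varrho(Y,Y)\geq11\kappa|Y^\perp|^2-\kappa|Y|^2 .
\end{equation}
Here the metric is $g_1\oplus g_2$, and $Y^\perp$ is the part of $Y$ orthogonal to $\nabla_x\varrho$
and $\nabla_y\varrho$. Then every bounded joint solution $K$ on $\{\varrho>0\}$ extends to the ball of
radius $\delta$ about $(0,0)$, and is bounded there by $C\sup|K|$. The constants $\delta$ and $C$ depend
only on $\kappa$, the radii, and bounds for $\varrho$ and the coefficients.
\end{lem}

\begin{proof}
Take normal coordinates $(x_1,x')$ and $(y_1,y')$ in which
$d\varrho(0)=\alpha_1dx_1+\alpha_2dy_1$, with $\alpha_j>0$. Put
\[
\varphi_j(x)=\alpha_jx_1+\kappa(4|x'|^2-x_1^2),\qquad \psi_j(x)=\varphi_j(x)-\kappa|x|^2 .
\]
Choose $\beta$ small. On the cylinder $\{|x_1|,|x'|<\beta\}$ we then have $|\varphi_j|\leq3|x|$ and
$\tr_\Pi\Hess\psi_j\geq\kappa$. By \eqref{levi}, $\varrho\geq\varphi_1(x)+\varphi_2(y)$ on the product
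of the cylinders. For small $\eps>0$ define subsets of the cylinder by
\begin{gather*}
\Omega_j=\{-\eps<\varphi_j<\eps+\eps^3\},\qquad \mc A_j=\Omega_j\cap\{\varphi_j>\eps\},\\
\mc N_j=\{|x'|<\beta/2,\ \varphi_j<\eps+\eps^3/2,\ \psi_j>-\eps^3\}.
\end{gather*}
Then $K$ is defined on $\Omega_1\times\mc A_2$ and on $\mc A_1\times\Omega_2$.

Take $\chi\in C_0^\infty(\Omega_j)$ equal to $1$ where $|x'|\leq\beta/2$ and
$-\eps+\eps^3\leq\varphi_j\leq\eps+\eps^3/2$. On the part of $\supp d\chi$ where
$\varphi_j\geq\eps+\eps^3/2$, which is compact in $\mc A_j$, we have
$\psi_j\leq\eps+\eps^3-\kappa\eps^2/9\leq\eps$. On the rest of $\supp d\chi$ we have
$\psi_j\leq-\eps-\kappa\eps^2/10$. If $P_ju=0$ in $\Omega_j$, we apply \eqref{carl} to $\chi u$ with
$\Psi=\tau\psi_j$, and use interior estimates. For large $\tau$ this gives
\[
\|u\|_{L^2(\mc N_j)}\leq Ce^{\tau\eps^3}\Big(e^{\tau\eps}\|u\|_{L^2(\mc A_j)}
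+e^{-\tau(\eps+\kappa\eps^2/10)}\|u\|_{L^2(\Omega_j)}\Big).
\]
Optimizing in $\tau$, we get the hypothesis of Lemma \ref{cross}. Here $H_j$ is the space of $L^2$
solutions on $\Omega_j$, the maps $\gamma_j$ and $L_j$ are the restrictions to $\mc A_j$ and $\mc N_j$,
and
\[
\theta_j=\frac{\eps+\kappa\eps^2/10-\eps^3}{2\eps+\kappa\eps^2/10}>\frac12 .
\]
We obtain a joint solution on $\mc N_1\times\mc N_2$, equal to $K$ when $x\in\mc A_1$. Interior
estimates bound it near $(0,0)$.

Each $\mc N_j$ contains a segment of the positive first axis joining $0$ to $\mc A_j$. On the product
of these segments, $\varrho>0$ except at $(0,0)$. By unique continuation the new solution equals $K$
near that set. It therefore equals $K$ on the part of a small ball about $(0,0)$ where $\varrho>0$,
since that part is connected.
\end{proof}

Suppose that the lemma applies uniformly at all points of a part of $\{\varrho=0\}$. If the balls of
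radius $\delta/4$ about two such points meet, then each lies in the ball of radius $\delta$ about the
other point. So the extensions agree by unique continuation, and $K$ extends to a uniform
neighborhood of that part.

We will apply this to distance functions. Let $s=d(x,y)$ for a metric with sectional curvatures at most
$-\kappa_0$, where $0<\kappa_0\leq1$, and identify the tangent spaces at $x$ and $y$ by parallel
transport. By the second variation formula, $\Hess s$ is the index form of the normal Jacobi field with
end values $Y_1^\perp$ and $Y_2^\perp$. Hence
\begin{equation}\label{convex}
\Hess s(Y,Y)\geq C^{-1}\big(|Y_1^\perp-Y_2^\perp|^2+\kappa_0|Y^\perp|^2\big),
\end{equation}
where $C$ depends only on upper and lower bounds for $s$.

\begin{proof}[Proof of Proposition \ref{kernel}]
\emph{Step 1: one scale.} Rescale by $\delta_{z,\ell}$. In $\XX$ let
\[
\Omega_1=\{|x|<\tfrac14\},\quad \Omega_2=\{\tfrac12<|y|<2\},\quad
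\mc N_1=\{|x|<\eps\},\quad \mc N_2=\{\tfrac34<|y|<\tfrac32\}.
\]
Let $H_j=\{U\in H^k(\Omega_j):P_j^aU=0\}$. Let $\gamma_j=\gamma$, with values in $L^2$, and let $L_j$
be the restriction to $H^l(\mc N_j)$, where $l>N+2+m$. Corollary \ref{ucp} gives an exponent
$\theta_2>0$. For $\eps$ small and $k$ large it also gives $\theta_1>1-\theta_2$. Take
$k_1=\gamma_yG_1^0$ and $k_2=\gamma_xG_2^0$, formed from the rescaled kernels. They are uniformly
bounded by (ii), and they have the same image because the ends are tangent. Lemma \ref{cross} yields a
joint solution $K=(\rho\rho')^aK^0$ on $\mc N_1\times\mc N_2$. The function $K^0$ is uniformly bounded
in $C^{N+2}$, and
\begin{equation}\label{traces}
\gamma_xK^0=\gamma_xG_2^0,\qquad \gamma_yK^0=\gamma_yG_1^0 .
\end{equation}

We claim that for $y=(1,0)$ the difference $K-G_1$ is $O(\ell^\infty)$ for $x$ near the origin. As a
function of $y\in\Omega_2$, each component $U$ of $\gamma_x(G_2^0-G_1^0)$ satisfies $\gamma U=0$.
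Moreover $P_2^aU$ is $P_1^a-P_2^a$ applied to a component of $\gamma_xG_1^0$, so it is
$O((\ell\rho')^\infty)$. By Lemma \ref{twoconst} and three ball inequalities, $U=O(\ell^\infty)$ at
$(1,0)$. The same holds for its derivatives in $x$ along the boundary. In view of \eqref{traces}, a
second application of Lemma \ref{twoconst}, to $K^0(\cdot,y)-G_1^0(\cdot,y)$, proves the claim.

\emph{Step 2: all scales.} We return to the original coordinates. Let $\mc D_1$ be the union of the
boxes $\delta_{z,\ell}\mc N_1\times\delta_{z,\ell}\mc N_2$. If $(x,y)$ lies in two boxes, so does the
vertical segment from $x$ to the boundary, paired with $y$. By \eqref{traces} and
Corollary \ref{ucp}(a), the two solutions agree at $(x,y)$. So they define a bounded joint solution on
$\mc D_1$. Choosing the box with center $z$ and $\ell=\|(\rho',z^{-1}z')\|$, we see that near the
origin $\mc D_1$ contains
\[
\mc D_1'=\{\rho<\eps'(\rho'+\|z^{-1}z'\|)\}
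\]
for small $\eps'$. Exchanging the roles of the variables gives a joint solution on the symmetric set
$\mc D_2'$.

If $(x,y)\in\mc D_1'\cap\mc D_2'$, then $\rho'\leq C\eps'\ell$. The vertical segment below $y$, paired
with $x$, then stays in the box just chosen. It also stays in $\mc D_2'$. Both solutions satisfy
\eqref{traces}, so they agree at $(x,y)$. By \eqref{geom}, $\mc D_1'\cup\mc D_2'$ contains all pairs
near the origin with $d_g>R_0$, for some fixed $R_0$. Thus $K$ is a bounded joint solution for
$d_g>R_0$.

\emph{Step 3: reducing the radius.} Let $r_0/2\leq s\leq R_0$. By \eqref{convex}, the function
$\varrho=d_g-s$ satisfies \eqref{levi} uniformly, once $y$ is so close to the origin that $g_2-g_1$ is
small. Lemma \ref{extend} reduces the radius by a fixed amount, on a smaller neighborhood of the origin.
After finitely many steps $K$ is defined and bounded for $d_g>r_0/2$.

Apply the claim of Step 1 with $\delta_{z',\rho'}$. It shows that $(K-G_1)(\cdot,y)$ is
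$O(\rho'^\infty)$ on a ball of fixed radius at a fixed distance from $y$, which we may take larger than
$R_0$. This function is a bounded solution of $P_1$. Three ball inequalities show that it is
$O(\rho'^\infty)$ for $3r_0/4\leq d_g\leq2$. Its derivatives in $(x,y)$ are bounded by elliptic
estimates, so they are $O(\rho'^\infty)$ by interpolation.
\end{proof}

\section{The local uniqueness theorem}\label{local}

The goal of this section is to prove

\begin{theo}\label{loc}
For two tangent ends there are $F=\Id+O(\rho^\infty)$ and $c=1+O(\rho^\infty)$ such that
$(F,c)^*(g_2,P_2,G_2)=(g_1,P_1,G_1)$ near the origin.
\end{theo}

We write $(g,P,G)$ for $(g_1,P_1,G_1)$. The constants $r_*$, $R$, $r_0$, $\ell$ below are chosen in
this order. Constants $C$ are independent of $r_0$, $\ell$ and the parameter $\sigma$. We write
$|\cdot|_j$ for the size, measured by $g$, of the covariant derivatives of order at most $j$ at a point.

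\subsection{The transfer operator}
Fix a small $r_*>0$. On a ball $B(y,r_*)$, solve $Pu=0$ with boundary values the harmonic polynomials of
degree at most two in normal coordinates. After scaling, these solutions are close to the polynomials.
We obtain two things, with uniform bounds.

First, the span of the solutions with affine boundary values contains a function $\xi_y^0$ with
$1$-jet $(1,0)$ at $y$. It also provides a function $\xi_y$, with values in the complexified tangent
space at $y$, whose $1$-jet at $y$ is $(0,\Id)$. Both depend smoothly on $y$.

Second, we get finitely many solutions $u_i$ whose $2$-jets form a basis of the hyperplane $\{Pu=0\}$
at each point near $y$. Hence for every second order operator $Q'$ there is a function $\beta$ such that
\begin{equation}\label{span}
|Q'-\beta P|_1\leq C\max_i|Q'u_i|_1\quad\text{at }y .
\end{equation}

Let $r_0\ll r_*$, and take $K$ from Proposition \ref{kernel} with radius $r_0/4$. For a solution $u$ of
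$Pu=0$ near $\bar B(y,r_0/4)$ define
\begin{equation}\label{transfer}
\mc Tu(y)=\int K(x,y)\,P(\vartheta u)(x)\,\dvol_g(x),
\end{equation}
where $\vartheta$ is a cutoff equal to $1$ near that ball. By Green's formula this does not depend on
$\vartheta$. So $\vartheta$ can be kept fixed as $y$ varies, and $P_2\mc Tu=0$. With $G$ in place of $K$
the integral equals $u(y)$. Hence $\mc Tu-u=O(\rho^\infty)$ on $B(y,r_*/2)$, uniformly for bounded
solutions on $B(y,r_*)$.

We now replace $K(x,y)$ by $\mc T(G(x,\cdot))(y)$. This is again a joint solution, and it equals
$G+O(\rho^\infty)$ for $r_0/3\leq d_g\leq1$. It defines the same operator $\mc T$, because
$\int G(x,\cdot)P(\vartheta u)(x)\,\dvol_g(x)=\vartheta u$. With this choice, $w=K-G$ satisfies
\begin{equation}\label{repro}
w(x,y)=\int w(x',y)\,P\big(\vartheta\,G(x,\cdot)\big)(x')\,\dvol_g(x'),\qquad x\notin\supp\vartheta .
\end{equation}
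Suppose that $K(\cdot,y)$ is continued to the exterior of a smaller ball. Then \eqref{transfer} and
\eqref{repro} hold for cutoffs equal to $1$ near that ball, by Green's formula and unique continuation
in $x$.

Next we fix the gauge. By the implicit function theorem, the equations
\[
\Re\frac{\mc T\xi_y}{\mc T\xi_y^0}(F(y))=0,\qquad c(y)=\mc T\xi_y^0(F(y))
\]
define a diffeomorphism $F=\Id+O(\rho^\infty)$ and a complex function $c=1+O(\rho^\infty)$ near the
origin. We replace $\mc Tu$ by $c^{-1}F^*\mc Tu$, the kernel $K(x,y)$ by $c(y)^{-1}K(x,F(y))$, and $P_2$
by
\begin{equation}\label{newp}
\alpha\,c^{-1}(F^*P_2)\,c ,\qquad \alpha=1+O(\rho^\infty) .
\end{equation}
We write $g_2$ for the metric defined by the principal part of the new $P_2$. The real function $\alpha$
is chosen so that $h=g_2^{-1}-g^{-1}$ has zero trace with respect to $g$. The properties above remain
true, with $K$ defined for $r_0/2<d_g<1$. In addition
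\begin{equation}\label{normal}
\mc T\xi_y^0(y)=1,\qquad \mc T\xi_y(y)=i\,\Xi(y),
\end{equation}
where $\Xi$ is a \emph{real} vector field. Let $Q=P_2-P$. We will prove that $Q=0$ near the origin.

Finally we rescale by $\delta_\ell$ and work on $\mc C$. Then $Q$, $\Xi$, the differences $\mc Tu-u$,
and $w$ for $d_g>r_0/2$ are all $O((\ell\rho)^\infty)$.

\subsection{A family of conformal metrics}
Let $p$ be a smooth convex function which vanishes exactly on $(-\infty,0]$ and is affine on
$[2,\infty)$. For $\sigma\geq1$ put
\[
\chi_\sigma(t)=\int_1^\sigma p(1+\tau t)\,d\tau,\qquad \psi=\log(1/r_0)+\chi_\sigma(\phi),\qquad
r=e^{-\psi}.
\]
The function $\chi_\sigma$ is convex and nondecreasing. We have $r=r_0$ where $\phi\leq-1$, and
$r\to0$ as $\sigma\to\infty$ where $\phi\geq0$. For bounded $\sigma$, the function $r$ is bounded below
and $\pl_\sigma\psi$ is bounded, because $\phi\leq1$.

The integrand vanishes for $\tau>\tau_0$, where $\tau_0=1/|t|$ if $t<-1/\sigma$, and $\tau_0=\sigma$
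otherwise. So $|\chi_\sigma^{(j)}(t)|\leq C_j\tau_0^{j+1}$ for $j\geq1$, while
$\chi_\sigma(t)\geq p(\frac12)(\frac12\tau_0-1)$. With \eqref{phi} this gives
\begin{equation}\label{psi}
|\nabla^j\psi|\leq C_j\psi^{j+1},\qquad \tr_\Pi\Hess\psi\geq0,\qquad \langle d\psi,db\rangle\geq0 .
\end{equation}

Let $(\til g,\til P,\til G)=(\Id,r^{-n})^*(g,P,G)$, so that $\til g=r^{-2}g$. Likewise let
$\til P_2=r^{n+2}P_2r^{-n}$ and $\til w=r(x)^nr(y)^nw$. Let $s(x,y)$ be the distance for $\til g$. The
sectional curvature of $\til g$ on a plane $\Pi$ is
\begin{equation}\label{curv}
r^2\big(\sec_g(\Pi)-\tr_\Pi\Hess\psi+|d\psi|_\Pi^2-|d\psi|^2\big)\leq-r^2/5 .
\end{equation}
Put $\eta=r^{3/2}$. Given $R$, and for small $r_0$, consider normal coordinates for $\til g$ on a ball
of radius $10R$. There $r$ varies by a factor at most $2$, and
\begin{equation}\label{flat}
\til g=|dx|^2+O(\eta),\qquad \til P=\Delta_{\til g}+O(\eta),\qquad
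\til G=c_ns^{-2n}+O(\eta)\ \ (s\geq\tfrac12),
\end{equation}
together with any fixed number of derivatives. The first two statements hold because the curvature
tensor of $\til g$ and the potential of $\til P$ are $O(r^2\psi^C)$, by \eqref{psi}. For the third, use
normal coordinates for $g$ scaled by $1/r$. In them $\til g=e^{2\zeta\cdot x}|dx|^2+O(r^2\psi^C)$, with
$|\zeta|\leq Cr\psi^2$. To first order in $\zeta$ the distance is $|x-y|(1+\zeta\cdot(x+y)/2)$. Hence
$s=d_g\,(r(x)r(y))^{-1/2}(1+O(\eta))$, and \eqref{hadamard} applies.

We measure the difference of the operators by
\[
q=|h|_1+r|Q|_0 .
\]
Measured by $\til g$, the coefficients of $\til P_2-\til P$ are $O(q)$, and so are the first derivatives
of its principal coefficients.

\subsection{The energy estimate}
In the next lemma, norms and integrals refer to $\til g\oplus\til g$ unless otherwise indicated, and
$r=r(y)$. Let $\Sigma=\{1\leq s\leq4\}$. Fix a cutoff $\vartheta=\vartheta_0(s(\cdot,y))$ equal to $1$
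for $s\leq2$ and to $0$ for $s\geq3$.

\begin{lem}\label{energy}
There is $R$ such that the following holds for small $r_0$. Suppose that $q\leq r^{5/2}$ on $\mc C$.
Let $W$ be smooth and $O(\rho^\infty)$ on $\{1\leq s\leq2R\}$, and zero where $\phi(y)\leq-3$. Suppose
that $\til P_xW=0$, and that $W$ satisfies \eqref{repro} for $(\til g,\til P,\til G)$ when $s\geq4$.
Then
\[
\int_\Sigma r^2|W|^2\leq C\int_{1\leq s\leq2R}|\til P_{2,y}W|^2 .
\]
\end{lem}

\begin{proof}
In this proof we write $C_R$ for constants that depend on $R$. We identify the tangent spaces at $x$
and $y$ by parallel transport, so that $\omega:=\nabla_xs=-\nabla_ys$. Let $DW=\nabla_xW+\nabla_yW$, and
put
\[
I=\int_\Sigma|DW|^2,\qquad I'=\int_\Sigma r^2|\nabla_x^\perp W|^2,\qquad
J=\int_\Sigma r^2\big(|\nabla W|^2+|W|^2\big).
\]
Note that $\eta^2\leq r_0r^2$ and $q\leq r_0^{1/2}r^2$. The decay of $W$ justifies all integrations by
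parts.

\emph{Step 1: $J\leq C(I+I')$.} Write $x=\exp_yv$. Let $D'W$ be the gradient in $y$ when $v$ is moved by
parallel transport. By \eqref{flat}, $D'W=DW+O(\eta)|\nabla W|$. Let $\|\cdot\|_y$ be the $L^2(dv)$
norm on $\{1\leq|v|\leq4\}$. Then $\mathsf n(y)=\|W\|_y$ satisfies $r|d\mathsf n|_g\leq\|D'W\|_y$. By
\eqref{phi} and \eqref{psi}, $\dv_g(r^{-2n}\nabla^gb)\geq r^{-2n}/3$. We multiply this by
$\mathsf n^2$, integrate by parts and apply the Cauchy--Schwarz inequality, to get
\[
\int\mathsf n^2r^{-2n}\,\dvol_g\leq C\int\|D'W\|_y^2\,r^{-2m}\,\dvol_g .
\]
This says that $\int_\Sigma r^2|W|^2\leq C(I+r_0J)$.

Next fix $y$ and write $\til P_xW=0$ in polar coordinates. It shows that all first derivatives of
$\pl_sW$ are bounded in $H^{-1}$ of the annulus by $C(\|\nabla_x^\perp W\|_y+\|W\|_y)$. Ne\v cas'
inequality $\|f\|_{L^2}\leq C(\|\nabla f\|_{H^{-1}}+\|f\|_{H^{-1}})$ gives the same bound for
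$\|\pl_sW\|_y$. Finally $|\nabla_yW|\leq|\nabla_xW|+|DW|$. For small $r_0$ we obtain $J\leq C(I+I')$.

\emph{Step 2: the region $s\geq4$.} Integrating by parts once, we write \eqref{repro} as
\[
W(y,v)=\int_{2\leq|v'|\leq3}M(y,v,v')\,W(y,v')\,dv' .
\]
By \eqref{flat}, $M=M_0(v,v')+O(\eta)$ in $C^1$. Here $M_0$ is the Euclidean kernel, which is rotation
invariant and $O(|v|^{-2n})$. Differentiating in $y$ with $v$ and $v'$ parallel, we find for
$4\leq s\leq2R$
\[
|W|+|\nabla_xW|\leq C_R\|W\|_y,\qquad
|DW|\leq Cs^{-2n}\|DW\|_y+C_R\,\eta\big(\|\nabla W\|_y+\|W\|_y\big).
\]
Consequently
\begin{equation}\label{outer}
\begin{gathered}
\int_{1\leq s\leq2R}r^2(|\nabla W|^2+|W|^2)\leq C_RJ,\qquad
\int_{1\leq s\leq2R}|DW|^2\leq C_R(I+r_0J),\\
\frac1R\int_{R\leq s\leq2R}|DW|^2\leq CR^{1-2n}I+C_Rr_0J .
\end{gathered}
\end{equation}

\emph{Step 3: the identity.} Let $\til g_2=r^{-2}g_2$ and $\Lambda=|d_ys|^2_{\til g_2}$. Define
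\[
\mc G=\til g^{-1}\oplus(-\Lambda^{-1}\til g_2^{-1}),\qquad \mathsf X=\mc G\,ds,\qquad
LW=\dv(\mc G\,dW),\qquad \mc H=-\tfrac12\mc L_{\mathsf X}\mc G .
\]
The choice of $\Lambda$ gives $\mathsf Xs=0$. Let $f(s)$ be equal to $s$ on $[1,4]$ and to $4$ on
$[4,R]$, and let it decrease linearly to $0$ on $[R,2R]$. We multiply $LW$ by $f\,\mathsf X\bar W$ and
integrate over $\{1\leq s\leq2R\}$. Since
\[
\Re\,\mc G(dW,d\mathsf X\bar W)=\tfrac12\mathsf X\big(\mc G(dW,d\bar W)\big)+\mc H(dW,d\bar W)
\]
and $\mathsf X$ is tangent to the level sets of $s$, we obtain
\begin{multline}\label{identity}
\int_{s=1}|\mathsf XW|^2\,\frac{dS}{|ds|}+\int f'|\mathsf XW|^2+\int f\,\mc H(dW,d\bar W)\\
=-\Re\int f\,LW\,\mathsf X\bar W+\frac12\int f\,(\dv\mathsf X)\,\mc G(dW,d\bar W).
\end{multline}

If $g_2=g$, then $\mc G$ is parallel and $\mc H(dW,d\bar W)=\Hess s(Y,\bar Y)$, with
$Y=(\nabla_xW,-\nabla_yW)$. In general $\mc G$ and $\mathsf X$ differ from this case by $O(q)$ in
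$C^1$. With \eqref{flat} and $\til P_xW=0$, we get
\begin{gather*}
\mc H(dW,d\bar W)=\Hess s(Y,\bar Y)+O(q)|\nabla W|^2,\qquad
\mathsf XW=\omega\cdot DW+O(q)|\nabla W|,\\
\dv\mathsf X=O(\eta),\qquad |\mc G(dW,d\bar W)|\leq C|DW||\nabla W|+O(q)|\nabla W|^2,\\
|LW|\leq C|\til P_{2,y}W|+O(\eta)(|\nabla W|+|W|).
\end{gather*}
By \eqref{convex} and \eqref{curv}, $\Hess s(Y,\bar Y)$ is nonnegative. On $\Sigma$ it is at least
$C^{-1}(|D^\perp W|^2+r^2|\nabla_x^\perp W|^2)$, and there $f'=1$. Also $f'\geq0$ for $s\leq R$, and
$|f'|=4/R$ for $s\geq R$. We drop the boundary term in \eqref{identity}, and use \eqref{outer} and the
Cauchy--Schwarz inequality. The result is
\[
I+I'\leq\big(CR^{1-2n}+\tfrac14\big)I+C_Rr_0^{1/2}J+C_R\int_{1\leq s\leq2R}|\til P_{2,y}W|^2 .
\]
Since $n\geq1$, we can fix $R$ so that $CR^{1-2n}\leq1/4$. For small $r_0$, Step 1 absorbs the term in
$J$ and gives the lemma.
\end{proof}

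\subsection{Shrinking the radius}
Consider the following statement.
\begin{itemize}
\item[$(I_\sigma)$] $K$ extends to a bounded joint solution on $\{y\in\mc C,\ s>1,\ d_g<1\}$, and
$q\leq r^{m+1/2}$ on $\mc C$.
\end{itemize}

\begin{lem}\label{improve}
If $r_0$ is small and then $\ell$ is small, both independently of $\sigma$, then $(I_\sigma)$ implies the
following.
\begin{itemize}
\item[(a)] $K$ extends boundedly to $s>1-\delta$, where $\delta>0$ is uniform for bounded $\sigma$.
\item[(b)] $q\leq\frac12r^{m+1/2}$ on $\mc C$.
\end{itemize}
\end{lem}

\begin{proof}
As $m\geq2$, we have $q\leq r^{5/2}$. By \eqref{convex} and \eqref{curv}, the Hessian of $s$ for
$\til g\oplus\til g_2$ is at least $C^{-1}r^2|Y^\perp|^2-Cr^{5/2}|Y|^2$ at $s=1$. So \eqref{levi} holds
for $\varrho=s-1$, with $\kappa$ a small multiple of $r^2$. For bounded $\sigma$, the function $r$ is
bounded below, and Lemma \ref{extend} applies uniformly at all points with $s=1$ and $\phi(y)\geq-2$.
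Where $\phi(y)\leq-3/2$ we have $s=d_g/r_0$ near the diagonal, and $K$ is already defined for $s>1/2$.
The two definitions agree by unique continuation in $x$. This proves (a).

As at the end of Section \ref{mixed}, three ball inequalities in $x$ now show that $w=O(\rho^\infty)$
for $1\leq s\leq2R$. The constants in this statement may depend on $\sigma$, and will not be used.

Let $\chi$ be a function of $\phi(y)$ equal to $1$ for $\phi\geq-2$ and to $0$ for $\phi\leq-3$. We apply
Lemma \ref{energy} to $W=\chi\til w$, for which
\[
\til P_{2,y}W=-\chi(\til P_2-\til P)_y\til G+[\til P_2,\chi]\til w .
\]
The commutator is supported where $r=r_0$. Its norm is independent of $\sigma$ and tends to $0$ with
$\ell$. By $(I_\sigma)$, the squared norm of the first term is at most
\[
C\int_{\mc C}q^2r^{-2m}\,\dvol_g\leq C\int_{\mc C}q^{2/(2m+1)}\,\dvol_g
\leq C\int_{\mc C}|Q|_1^{2/(2m+1)}\,\dvol_g .
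\]
The last integral is independent of $\sigma$ and tends to $0$ with $\ell$, because
$Q=O((\ell\rho)^\infty)$. For small $\ell$, the function $\mathsf n(y)=\|\til w\|_y$ therefore satisfies
\begin{equation}\label{l2}
\int_{\phi>-2}\mathsf n^2r^{-2n}\,\dvol_g\leq1 .
\end{equation}

By \eqref{transfer}, for any solution $u$,
\[
|\mc Tu(y)-u(y)|\leq C\,\mathsf n(y)\sup_{s(\cdot,y)\leq3}\big(|u|+r|du|_g\big).
\]
Taking $u=\xi_y$ gives $|\Xi|\leq Cr\mathsf n$. Now fix $y_0$ with $\phi(y_0)\geq-1$, and let $u$ be one
of the solutions $u_i$ on $B(y_0,r_*)$. Put $v=\mc Tu-u-i\,\Xi u$. The solution
$u-u(y)\xi_y^0-du(y)\xi_y$ vanishes to second order at $y$. Applying the last inequality to it and using
\eqref{normal}, we get $|v|\leq Cr^2\mathsf n$ near $y_0$.

Let $B$ be the $g$-ball about $y_0$ of radius $r(y_0)^\eps$. By \eqref{psi}, $r\asymp r(y_0)$ on $B$, so
\eqref{l2} gives
\[
\|\Xi\|_{L^2(B)}\leq Cr^m,\qquad \|v\|_{L^2(B)}\leq Cr^{m+1} .
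\]
The functions $\Xi$ and $v$ do not depend on $\sigma$. For any fixed $M$, their $C^M$ norms are at most
$1$ when $\ell$ is small. We interpolate on $B$, with $\eps$ small and $M$ large depending only on $n$.
At $y_0$ this gives
\[
|\Xi|_3\leq Cr^{m-1/4},\qquad |v|_3\leq Cr^{m+3/4} .
\]

Since $Pu=0$ and $P_2\mc Tu=0$, we have $Qu=-P_2(i\,\Xi u+v)$. By \eqref{span} and $\tr_gh=0$, it
follows that $|Q|_1\leq Cr^{m-1/4}$. The same equation can be written
\[
\big(Q+i[P,\Xi]\big)u=-P_2v-iQ\,\Xi u .
\]
In the norm $|\cdot|_1$, the right side is $O(r^{m+3/4}+r^{2m-1/2})=O(r^{m+3/4})$. The operator
$[P,\Xi]$ has real principal part. So $h$ is, up to sign, the real trace free part of the principal
coefficient of $Q+i[P,\Xi]$. Now \eqref{span} gives $|h|_1\leq Cr^{m+3/4}$.

Thus $q\leq Cr^{m+3/4}$ at $y_0$, which is at most $\frac12r^{m+1/2}$ for small $r_0$. Where
$\phi\leq-1$ we have $r=r_0$, and (b) holds for small $\ell$.
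\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}]
For small $\ell$ the statement $(I_1)$ holds, since then $r=r_0$. The derivative $\pl_\sigma\psi$ is
bounded for bounded $\sigma$. By Lemma \ref{improve}, $(I_\sigma)$ therefore implies $(I_{\sigma'})$ for
$\sigma\leq\sigma'\leq\sigma+\delta'$, where $\delta'>0$ is uniform for bounded $\sigma$. So
$(I_\sigma)$ holds for all $\sigma$. Letting $\sigma\to\infty$, we get $Q=0$ on $\{\phi>0\}$, which is a
neighborhood of the origin.

We return to the original $(g_2,P_2,G_2)$. We have shown that $P_1$ equals \eqref{newp}. The principal
parts give $F^*g_2=\alpha g_1$. The first order terms give $2\,dc/c+n\,d\alpha/\alpha=0$. Since $\alpha$
and $c$ tend to $1$ at the boundary, $c=\alpha^{-n/2}$ is positive. Hence $(F,c)^*$ takes $(g_2,P_2)$ to
$(g_1,P_1)$.

It takes $G_2$ to a kernel $G_2'$ such that $G_2'-G_1$ solves $P_1$ in each variable, also across the
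diagonal. The function $(\rho\rho')^{-a}(G_2'-G_1)$ vanishes to infinite order on
$\{\rho=\rho'=0,\ z\neq z'\}$. Apply Corollary \ref{ucp}(a) first to its $x$-jets at $\rho=0$, as
functions of $y$, and then in $x$. We find that $G_2'=G_1$ on an open set, and so near the origin.
\end{proof}

\section{The inverse problem}\label{inverse}

Assume \eqref{data} for an admissible $\la$. From now on $(g_j,P_j,G_j)$ are the original triples, with
$P_j=\Delta_{g_j}-E$. We first prove that they are globally gauge equivalent.

\begin{prop}\label{global}
There are a diffeomorphism $F:X_1\to X_2$ and a function $c>0$, tending to $1$ at infinity, such that
$(F,c)^*(g_2,P_2,G_2)=(g_1,P_1,G_1)$. Near a point $z_0\in\Gamma$, both are smooth up to the boundary,
and there $F=\Id$ and $c=1$ on the boundary.
\end{prop}

\begin{proof}
Proposition \ref{jets} and Theorem \ref{loc} give a gauge equivalence $(F_0,c_0)$ on the interior part
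$\mc W_0$ of a connected neighborhood of $z_0$. It has the stated boundary behavior.

Call $(\mc W,F,c)$ a \emph{matching} if $\mc W\supset\mc W_0$ is open and connected,
$F:\mc W\to X_2$ is a local diffeomorphism, $(F,c)$ extends $(F_0,c_0)$ and takes $(g_2,P_2)$ to
$(g_1,P_1)$, and
\begin{equation}\label{match}
c(x)c(y)G_1(x,y)=G_2(F(x),F(y)),\qquad x\in\mc W,\ y\in\mc W_0,
\end{equation}
wherever both sides are defined. By unique continuation, $G_j(x,\cdot)$ does not vanish on any open
set, and for distinct points $x$ these functions are not proportional on any open set. As in the source
embedding of \cite{LLS}, \eqref{match} therefore determines $F(x)$ and $c(x)$, and forces $F$ to be
injective. So there is a largest matching $(\mc W,F,c)$. By unique continuation in $y$, \eqref{match}
holds on $\mc W\times\mc W$.

Next we construct complete metrics for which $F$ is an isometry. Complex hyperbolic space of dimension
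$2m\geq4$ is Einstein and does not have constant curvature, so its Weyl tensor is nonzero. Hence the
norm $\mathsf w_j$ of the Weyl tensor of $g_j$ tends at infinity to a positive constant, the same for
$j=1,2$. For $f\in C_0^\infty(\mc W_0)$ put
\[
u_1^f=\int G_1(\cdot,y)f(y)\,\dvol_{g_1}(y),\qquad
u_2^f=\int G_2(\cdot,F_0(y))\frac{f(y)}{c_0(y)}\,\dvol_{g_1}(y).
\]
These functions tend to $0$ at infinity, and $u_1^f=c^{-1}F^*u_2^f$ on $\mc W$. For each $j$ they have no
common zero. By compactness we can choose finitely many $f$ so that $e_j=\sum|u_j^f|^2$ is positive
wherever $\mathsf w_j=0$, for both $j$. Set
\[
\beta_j=(\mathsf w_j^{2n}+e_j^2)^{1/(2n)},\qquad \hat g_j=\beta_jg_j .
\]
The functions $\beta_j$ are smooth and positive, and have the same positive limit at infinity. So the
metrics $\hat g_j$ are complete. By the conformal covariance of the Weyl tensor,
\begin{equation}\label{hat}
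c^{2/n}=F^*\beta_2/\beta_1,\qquad F^*\hat g_2=\hat g_1\quad\text{on }\mc W .
\end{equation}

Suppose that $\mc W\neq X_1$. Then there is a small $\hat g_1$-geodesic ball $B\subset\mc W$ whose
boundary is smooth and contains a point $x_0\notin\mc W$. On $B$, the isometry $F$ is given by the
exponential maps at the center and at its image. As $\hat g_2$ is complete, this formula extends $F|_B$
to a diffeomorphism on a neighborhood of $x_0$. We extend $c|_B$ by \eqref{hat}.

Pull back $(g_2,P_2,G_2)$ by this extension. We obtain two smooth triples near $x_0$ which agree on $B$.
Let $(\rho,z)$ be normal coordinates to $\pl B$ for $g_1$, orthonormal at $x_0$, with $\rho>0$ outside
$B$. On $\{\rho>0\}$, apply $(\Id,(2/\rho)^n)$ to both triples. The metrics become $4g_j/\rho^2$, and the
potentials are smooth up to $\rho=0$. The kernels become $4^{-n}(\rho\rho')^nG_j$, and they satisfy (ii)
by \eqref{hadamard}. So we have two tangent ends of exponent $n$ on the real model.

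By Theorem \ref{loc}, the two triples are related on $\{\rho>0\}$, near $x_0$, by a gauge transformation
equal to the identity to infinite order at $\rho=0$. Extending it by the identity on $B$, we get a smooth
gauge transformation taking $(g_2,P_2)$ to $(g_1,P_1)$ on a connected neighborhood of $x_0$. It equals
$(F,c)$ on $B$. By unique continuation in $x$ it satisfies \eqref{match}. It therefore agrees with
$(F,c)$ wherever both are defined, and enlarges $\mc W$. This is a contradiction.

Thus $\mc W=X_1$. The map $F$ is an injective local isometry from the complete manifold
$(X_1,\hat g_1)$ to the connected manifold $(X_2,\hat g_2)$. So it is a diffeomorphism, and $c\to1$ at
infinity by \eqref{hat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The conformal factor.} Let $g'=F^*g_2$. Applying $P_1=c^{-1-2/n}(\Delta_{g'}-E)c$ to the constant
function $1$ gives
\begin{equation}\label{yamabe}
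\Delta_{g'}c=E\big(c-c^{1+2/n}\big).
\end{equation}
If $E\notin\rr$, the imaginary part gives $c=1$. If $E>0$, then $c$ can have neither a maximum larger
than $1$ nor a minimum smaller than $1$. Since $c\to1$ at infinity, $c=1$. The value $E=0$ is not
admissible.

Let $E<0$. Suppose that $c-1=\rho^kf(z)+O(\rho^{k+1})$ near $z_0$, with $k\geq1$ and $f\not\equiv0$. The
leading term of \eqref{yamabe} gives $\frac14k(2m-k)=-\frac2nE$. Since $E<0$, this means $E\in\mc E_n$,
which is excluded. So $c-1=O(\rho^\infty)$ near $z_0$. By \eqref{yamabe}, $c-1$ solves
$(\Delta_{g'}+V)(c-1)=0$, with $V$ smooth in $X_1$ and up to the boundary near $z_0$.
Corollary \ref{ucp}(a) gives $c=1$.

Thus $F^*g_2=g_1$ and $R_1(\la)F^*=F^*R_2(\la)$ on $C_0^\infty(X_2)$.

\emph{Regularity at the boundary.} Every smooth function on $\pl X_j$ is the leading coefficient of some
$u\in\rho^{2\la}C^\infty(\bar X_j)$ with $P_ju\in\dot C^\infty$. By uniqueness in \eqref{poisson},
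$u=R_j(\la)P_ju$. By (R1), the leading coefficients of the functions $R_j(\la)f$, with
$f\in C_0^\infty(X_j)$, are therefore dense in $C^\infty(\pl X_j)$. In particular they have arbitrary
$1$-jets at any given point.

Let $z_1\in\pl X_1$. Choose $x_i\to z_1$ such that $F(x_i)$ converges to some $z_2\in\pl X_2$. For
$f^0,\dots,f^{2n+1}\in C_0^\infty(X_2)$, put $u_2^l=R_2(\la)f^l$ and $u_1^l=F^*u_2^l$, and let
\[
\zeta_j=\Big(|u_j^0|^{1/(2\Re\la)},\ \Re\frac{u_j^1}{u_j^0},\ \dots,\ \Re\frac{u_j^{2n+1}}{u_j^0}\Big).
\]
For each $j$, the map $\zeta_j$ is a smooth boundary chart at $z_j$ unless a certain nonzero real
polynomial in the $1$-jets of the leading coefficients vanishes. So we can choose the $f^l$ to make both
maps charts. We have $\zeta_2\circ F=\zeta_1$. Shrink the two charts so that their common image is a half
ball. The set of interior points of the first chart at which $F=\zeta_2^{-1}\zeta_1$ is open and closed,
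and contains $x_i$ for large $i$. Hence $F$ is smooth up to the boundary near $z_1$. The same holds for
$F^{-1}$, so $F$ extends to a diffeomorphism $\Phi:\bar X_1\to\bar X_2$.

\emph{The restriction to $\Gamma$.} We know that $\Phi=\Id$ on a neighborhood $\Gamma_0$ of $z_0$ in
the boundary. With the normalization of Section \ref{taylor}, the boundary densities agree on
$\Gamma_0$, and $\Phi^*\rho_2/\rho_1=1$ there. Let $z\in\Gamma$, and let $z'\in\Gamma_0$ be different
from $z$ and $\Phi(z)$. By \eqref{data} and the equality of the resolvents,
\[
S_2(z,z')=S_1(z,z')=\beta\,S_2(\Phi(z),z'),
\]
where $\beta\neq0$ does not depend on $z'$. The kernels are symmetric. So
$\mc P_2(\cdot,z)-\beta\,\mc P_2(\cdot,\Phi(z))$ is a solution which lies in $\rho^{2\la}C^\infty$, with
zero leading coefficient, near an open subset of $\Gamma_0$. Its whole Taylor series then vanishes there,
and it is zero by Corollary \ref{ucp}(a). By \eqref{leading}, $S_2(\cdot,z)$ is singular exactly at $z$.
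Hence $\Phi(z)=z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Write $E=-\frac n2p(m-p)$, with $p=k/2$ and $1\leq k\leq m$. Choose a smooth even function $c(t)>1$ on
$\rr$ such that $c=1+e^{-p|t|}$ for large $|t|$, $c'<0$ for $t>0$, and
\[
c''(0)=-E\big(c(0)-c(0)^{1+2/n}\big).
\]
This is possible because the right side is negative. Then
\[
\mathsf H=-\frac{c''+E(c-c^{1+2/n})}{c'}
\]
is smooth and odd. Put $\rho=e^{-|t|/2}$. For large $t$, $\mathsf H$ is a smooth function of
$e^{-pt}=\rho^k$, with value $p-2E/(np)=m$ at $\rho=0$. Let $\alpha>0$ be the even solution of
$m\alpha'=\mathsf H\alpha$ for which $\rho^2\alpha\to1$. Then $\rho^2\alpha$ is smooth up to $\rho=0$.

With the standard $(\Theta,J)$ on $S^{2n+1}$, the metric
\[
g=dt^2+\alpha\,d\Theta(\cdot,J\cdot)+\alpha^2\Theta^2
\]
on $\rr\times S^{2n+1}$ has the form \eqref{ach} at both ends. So does $c^{2/n}g$. By construction,
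$\Delta_gc=-c''-\mathsf Hc'=E(c-c^{1+2/n})$. Hence $(\Id,c)$ is a boundary gauge transformation which
takes $\Delta_g-E$ to $\Delta_{c^{2/n}g}-E$. Since $E<0$, $\la$ is admissible for both metrics, and they
have the same $S(\la)$.

Consider the least area of a closed hypersurface separating the two ends. Projecting to the sphere, we
see that it equals $\min\alpha^m$ for $g$ and $\min c^{2+1/n}\alpha^m$ for $c^{2/n}g$, up to a common
factor. The second number is strictly larger, so the metrics are not isometric.
\end{proof}

\section{Appendix}

Let $\Re\mu\geq0$, $4\mu\notin\zz$ and $\nu>0$. The decaying solution of \eqref{whittaker} is a multiple
of $w^{-1/2}W_{-\nu,\mu}(w)$. We normalize it as
\[
f_\nu(w)=w^\mu e^{-w/2}\int_0^\infty e^{-wt}\,t^{\mu+\nu-1/2}(1+t)^{\mu-\nu-1/2}\,dt .
\]
For a positive $s\in\frac12\zz$, the finite part $M_s(\nu,\nu')$ of
$\int_0^\infty w^sf_\nu f_{\nu'}\,dw/w$ is the value at $s$ of the meromorphic continuation of this
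integral. There is no pole at $s$, because $4\mu\notin\zz$.

\begin{lem}\label{moments}
{\rm (a)} For $\nu'=\nu$ we have $s(s^2-4\mu^2)M_s=(4s+2)\nu M_{s+1}+(s+1)M_{s+2}$.

{\rm (b)} For each fixed integer $i$,
\[
\lim_{\nu\to\infty}\nu^{s-2\mu}M_s(\nu,\nu+i)=\frac{\Gamma(s+2\mu)\Gamma(s)^2\Gamma(s-2\mu)}{\Gamma(2s)}
\neq0 .
\]
\end{lem}

\begin{proof}
Let $D=w\pl_w$ and $q=\mu^2+\nu w+w^2/4$. The function $f=f_\nu^2$ satisfies $D^3f=4qDf+2(Dq)f$. We
multiply by $w^{s-1}$ and integrate by parts. This gives (a) for large $\Re s$, and then for all $s$ by
continuation.

For (b), the substitution $t=\nu\tau$ gives
\[
\nu^{-\mu}f_{\nu+i}(w/\nu)=w^\mu e^{-w/(2\nu)}\int_0^\infty e^{-w\tau}\tau^{2\mu-1}
\Big(1+\frac1{\nu\tau}\Big)^{\mu-\nu-i-1/2}d\tau .
\]
The last factor tends to $e^{-1/\tau}$. For every $L$ it is $O(\min(1,\tau^L))$, uniformly for large
$\nu$. So these functions converge to $2K_{2\mu}(2\sqrt w)$, smoothly on $(0,\infty)$ and with uniform
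decay of any polynomial order at infinity. They solve equations with a regular singular point at $0$,
with exponents $\pm\mu$ and with convergent coefficients. Since $2\mu\notin\zz$, their Frobenius series
at $0$ also converge to those of the limit. Hence the finite parts converge to that of
$4\int_0^\infty w^sK_{2\mu}(2\sqrt w)^2\,dw/w$. Its value is the stated product of Gamma functions
\cite[6.576.4]{GR}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CFKU} C.~I. C\^arstea, A. Feizmohammadi, K. Krupchyk and G. Uhlmann,
\emph{The anisotropic Calder\'on problem and its linearizations from local boundary measurements},
arXiv:2612.32591.

\bibitem{DKN} T. Daud\'e, N. Kamran and F. Nicoleau,
\emph{On the hidden mechanism behind non-uniqueness for the anisotropic Calder\'on problem with data on
disjoint sets}, arXiv:1701.09056.

\bibitem{EG} P. Ebenfelt and S. Ganguly,
\emph{Rigidity of extremal and cscK Bergman metrics on pseudoconvex domains}, arXiv:2610.04590.

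\bibitem{EMM} C.~L. Epstein, R.~B. Melrose and G.~A. Mendoza,
\emph{Resolvent of the Laplacian on strictly pseudoconvex domains}, Acta Math. \textbf{167} (1991), 1--106.

\bibitem{GR} I.~S. Gradshteyn and I.~M. Ryzhik, \emph{Table of Integrals, Series, and Products},
7th ed., Academic Press, 2007.

\bibitem{GS} C. Guillarmou and A. S\'a Barreto,
\emph{Scattering and inverse scattering on ACH manifolds}, J. Reine Angew. Math. \textbf{622} (2008),
1--55; arXiv:math/0605538. Numbering refers to the arXiv version.

\bibitem{HPT} P.~D. Hislop, P.~A. Perry and S.-H. Tang,
\emph{CR-invariants and the scattering operator for complex manifolds with boundary},
Anal. PDE \textbf{1} (2008), 197--227.

\bibitem{HS} R. Hora and A. S\'a Barreto,
\emph{Inverse scattering with partial data on asymptotically hyperbolic manifolds},
Anal. PDE \textbf{8} (2015), 513--559.

\bibitem{H} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.

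\bibitem{IL} H. Isozaki and M. Lassas,
\emph{Inverse scattering on non-compact manifolds with general metric}, arXiv:2004.06431.

\bibitem{JS} M.~S. Joshi and A. S\'a Barreto,
\emph{Inverse scattering on asymptotically hyperbolic manifolds}, Acta Math. \textbf{184} (2000), 41--86.

\bibitem{LLS} M. Lassas, T. Liimatainen and M. Salo,
\emph{The Poisson embedding approach to the Calder\'on problem}, Math. Ann. \textbf{377} (2020), 19--67.

\bibitem{LL} X. Li and T. Liu, \emph{CSC Bergman metrics are Einstein on pseudoconvex domains},
arXiv:2609.24853.

\bibitem{M} R. Mazzeo,
\emph{Unique continuation at infinity and embedded eigenvalues for asymptotically hyperbolic manifolds},
Amer. J. Math. \textbf{113} (1991), 25--45.

\bibitem{OA} OpenAI,
\emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch},
preprint, September 2026, github.com/openai/math.

\bibitem{SB} A. S\'a Barreto,
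\emph{Radiation fields, scattering, and inverse scattering on asymptotically hyperbolic manifolds},
Duke Math. J. \textbf{129} (2005), 407--480.

\bibitem{Z} A. Zeriahi,
\emph{Bases communes dans certains espaces de fonctions harmoniques et fonctions s\'epar\'ement
harmoniques sur certains ensembles de $\cc^n$}, Ann. Fac. Sci. Toulouse Math. (5) \textbf{4} (1982),
75--102.

\end{thebibliography}
\end{document}
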